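\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Endpoint Brascamp-Lieb via random interpolation]{The endpoint perturbed Brascamp-Lieb inequality via random interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Zhang's endpoint perturbed Brascamp-Lieb inequality, of his multilinear $k_j$-plane theorem, and of the versions of both for algebraic varieties. The proof uses no algebraic topology. Guth's polynomial of high visibility is replaced by the polynomial through a random set of points, which we control using only the antisymmetry of a determinant.
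\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Endpoint Multilinear $k_j$-Plane Theorem}

Bennett, Carbery and Tao \cite{BCT} proved the multilinear Kakeya inequality away from the endpoint. Guth \cite{Guth} settled the endpoint, Bourgain and Guth \cite{BG} obtained its affine invariant form, and Zhang \cite{Zhang} passed from lines to planes and varieties of any dimension. In this paper we prove Zhang's theorems by an elementary argument.

A \emph{$k$-slab} will mean the $1$-neighborhood of an affine $k$-plane in $\R^d$, called its \emph{core}. The slabs of finite size in \cite{Zhang} are subsets of these. If the dimensions of the subspaces $V_1,\dots,V_n$ add up to $d$, we write $|V_1\wedge\cdots\wedge V_n|$ for the volume of the parallelepiped spanned by their orthonormal bases.

\begin{thm}[Affine Invariant Multilinear $k_j$-Plane Theorem \cite{Zhang}]\label{planethm}
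Let $n\ge2$ and let $k_1,\dots,k_n\ge1$ have sum $d$. For each $j$, let $\{T_{j,a}\}_a$ be a finite family of $k_j$-slabs with cores parallel to subspaces $V_{j,a}$, and let $\rho_{j,a}\ge0$. Then
\[
\int_{\R^d}\Big(\sum_{a_1,\dots,a_n}|V_{1,a_1}\wedge\cdots\wedge V_{n,a_n}|\prod_{j=1}^n\rho_{j,a_j}\chi_{T_{j,a_j}}\Big)^{\frac1{n-1}}
\lesssim_d\prod_{j=1}^n\Big(\sum_a\rho_{j,a}\Big)^{\frac1{n-1}}.
\]
\end{thm}

For uniformly transversal families the wedge product is bounded below, and one gets the unweighted $k_j$-plane theorem.

\subsection{The Endpoint Perturbed Brascamp-Lieb Inequality}

Let $\mathbf V=(V_1,\dots,V_n)$ be subspaces of $\R^d$ with $\dim V_j=k_j$, and let $B_j$ be the orthogonal projection onto $V_j^\perp$. Given positive exponents $\mathbf p=(p_1,\dots,p_n)$, the Brascamp-Lieb constant $BL(\mathbf V,\mathbf p)\in(0,\infty]$ is the best constant in
\begin{equation}\label{BL}
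\int_{\R^d}\prod_{j=1}^n(f_j\circ B_j)^{p_j}\le BL(\mathbf V,\mathbf p)\prod_{j=1}^n\Big(\int_{V_j^\perp}f_j\Big)^{p_j},\qquad f_j\ge0.
\end{equation}
Other linear surjections with the same kernels change the constant only by a Jacobian factor. We always write $P=\sum_jp_j$. If the constant is finite, then dilation forces $\sum_jp_j(d-k_j)=d$, and so $P\ge1$.

The main theorem was conjectured by Bennett, Bez, Flock and Lee \cite{BBFL}, who proved it with a loss of $R^\varepsilon$ for slabs of size $R$.

\begin{thm}[Endpoint Perturbed Brascamp-Lieb Theorem \cite{Zhang}]\label{mainthm}
Suppose $BL(\mathbf V,\mathbf p)<\infty$. There is a $\delta=\delta(\mathbf V,\mathbf p)>0$ with the following property. If $\mathbb T_j$ is a finite family of $k_j$-slabs whose cores have directions within $\delta$ of $V_j$ in the Grassmannian, for $1\le j\le n$, then
\[
\int_{\R^d}\prod_{j=1}^n\Big(\sum_{T\in\mathbb T_j}\chi_T\Big)^{p_j}\lesssim_{d,P}BL(\mathbf V,\mathbf p)\prod_{j=1}^n|\mathbb T_j|^{p_j}.
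\]
\end{thm}

Both theorems will follow from one statement about varieties, Theorem \ref{varietythm}. It also contains Zhang's variety theorems \cite[Theorems 6.1 and 8.1]{Zhang}.

The simplest earlier proof that we know is Zorin-Kranich's \cite{ZK}. Like Zhang's, it rests on Guth's visibility lemma. Guth proved that lemma with cup products in cohomology. The later proof of Carbery and Valdimarsson \cite{CV}, streamlined in \cite{ZK}, uses the Borsuk-Ulam theorem, a mollification in the space of polynomials, a colored net in the space of ellipsoids, and the isoperimetric inequality. We need none of these.

\subsection{Idea of the Proof}

The visibility lemma asks for a polynomial that changes sign often in each of many unit cubes. On each cube, the rate of sign change in the various directions defines a norm, and we want the unit ball of this norm to have small volume. This would follow if the polynomial bisected small translates of that ball. The difficulty is that the ball depends on the polynomial, so we cannot say in advance which sets are to be bisected.

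We avoid this circularity by not choosing the sets at all. Let $N$ be the dimension of the space of polynomials of degree at most $D$. Sample $N-1$ points from a probability measure $\nu$, and take the polynomial that vanishes at them. It is given by a determinant, so its sign is an antisymmetric function of $N$ points. This alone implies that \emph{any} given set of measure much larger than $1/N$ is nearly bisected with high probability (Lemma \ref{bisect}). We define the norms by averaging over the sample. Their unit balls are then not random, and the lemma applies to them directly.

The inequality behind Lemma \ref{bisect} is well known in quantum mechanics as a form of the Pauli exclusion principle; see \cite{Coleman} and \cite[Chapter 3]{LS}. Its use in the polynomial method is, as far as we know, new. Vanishing polynomials entered the Kakeya problem through Dvir \cite{Dvir}. The scheme of weights and norms on cubes is due to Guth \cite{Guth}, and the final use of H\"older's inequality follows \cite{Guth, CV}. From Zhang \cite{Zhang} we take three ideas: the wedge product estimate, intersecting a $k$-variety with $k$ translated hypersurfaces, and testing \eqref{BL} on a convex body. We include short proofs of all three steps. The formulation of Theorem \ref{varietythm} is Zorin-Kranich's \cite{ZK}, who also states the visibility lemma in terms of a probability measure on polynomials.

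\subsection{Outline of the Paper}

Section 2 constructs the random polynomial. Section 3 has two lemmas on convex bodies, Section 4 has the intersection estimate, and Section 5 proves the theorems. The proof of Theorem \ref{varietythm} quotes only the area formula and B\'ezout's inequality. To specialize it we use the Loomis-Whitney inequality for Theorem \ref{planethm} and, as Zhang does, the stability of the constant in \eqref{BL} for Theorem \ref{mainthm}.

A \emph{cube} is a closed unit cube of the standard lattice. For a cube $Q$, we write $Q'$ and $Q^*$ for the concentric closed cubes of side lengths $\frac12$ and $5$. We put $U=[-3,3]^d$, so that $Q\subseteq y+U$ whenever $y\in Q^*$. The volume $|\cdot|$ of a convex set is taken in its own dimension, and a point has volume $1$.

\section{A Random Polynomial with High Visibility}

\begin{lem}[Random Bisection]\label{bisect}
Let $\nu$ be a probability measure on $\R^d$. Let $F:(\R^d)^N\to[-1,1]$ be a Borel function that changes sign when any two of its $N\ge2$ arguments are exchanged. If $\omega$ has law $\nu^{N-1}$, then for every Borel set $E$,
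\[
\E\Big(\int_EF(x,\omega)\dd\nu(x)\Big)^2\le\frac{\nu(E)}N.
\]
\end{lem}

\begin{proof}
Put $g(\omega)=\int_EF(x,\omega)\dd\nu(x)$, and let $\|g\|$ be its norm in $L^2(\nu^{N-1})$. For $\mathbf x=(x_1,\dots,x_N)$, let $\hat{\mathbf x}_i$ be $\mathbf x$ with $x_i$ omitted, and define
\[
h_i(\mathbf x)=(-1)^{i-1}\chi_E(x_i)\,g(\hat{\mathbf x}_i).
\]
Since $F(\mathbf x)=(-1)^{i-1}F(x_i,\hat{\mathbf x}_i)$, in $L^2(\nu^N)$ we have
\[
\langle F,h_i\rangle=\|g\|^2,\qquad\|h_i\|^2=\nu(E)\|g\|^2.
\]

The $h_i$ are orthogonal. Indeed, for $i\ne l$ the only factors of $h_ih_l$ that involve $x_l$ are $\chi_E(x_l)g(\hat{\mathbf x}_i)$. Their integral in $x_l$ is the integral of $F$ over $E\times E$ in two of its arguments, which vanishes by antisymmetry. As $\|F\|\le1$, it follows that
\[
N\|g\|^2=\Big\langle F,\sum_ih_i\Big\rangle\le\Big\|\sum_ih_i\Big\|=\sqrt{N\nu(E)}\,\|g\|.\qedhere
\]
\end{proof}

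Now let $\mathcal Q$ be a finite set of cubes with weights $M(Q)>0$ that sum to $1$. Let $\nu$ be the probability measure with density $M(Q)$ on each $Q\in\mathcal Q$. Take an integer $D$ so large that $[-D,D]^d$ contains $Q^*+U$ for all $Q\in\mathcal Q$. Let $m_1,\dots,m_N$ be the monomials on $\R^d$ of degree at most $D$, so that $N=\binom{D+d}d\ge D^d/d!$. Set
\[
\Delta(x_1,\dots,x_N)=\det\big(m_a(x_b)\big)_{a,b=1}^N.
\]
The terms in the expansion of this determinant are distinct monomials. So $\Delta$ is a nonzero polynomial, and it is nonzero almost everywhere.

Let $\omega$ have law $\nu^{N-1}$. Then $\Delta(\cdot,\omega)$ is a polynomial of degree at most $D$ that vanishes at the $N-1$ points of $\omega$. We work with a smooth version of its sign,
\[
f_\omega(x)=\tanh\big(\lambda\Delta(x,\omega)\big).
\]
By dominated convergence we can fix $\lambda>0$ so large that
\begin{equation}\label{large}
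\E\,\frac1{|Q'|}\int_{Q'}|f_\omega(x)|\dd x\ge\frac34\qquad\text{for all }Q\in\mathcal Q.
\end{equation}
Since $\tanh$ is odd, Lemma \ref{bisect} applies to $F(x,\omega)=f_\omega(x)$.

\begin{defn}
Let $\mathcal F$ be the family consisting of the functions $f_\omega$ and the $d$ coordinate functions. Let $\mu$ be the measure on $\mathcal F$ obtained by adding to the law of $f_\omega$ a unit mass at each coordinate function. For $Q\in\mathcal Q$, define a norm on $\R^d$ by
\[
\|v\|_Q=\int_{\mathcal F}\int_Q|v\cdot\nabla f(x)|\dd x\dd\mu(f)=\sum_{i=1}^d|v_i|+\E\int_Q|v\cdot\nabla f_\omega(x)|\dd x.
\]
Let $K_Q$ be its closed unit ball.
\end{defn}

The coordinate functions play the role of Guth's extra hyperplanes, and $|K_Q|^{-1}$ plays the role of the visibility.

\begin{prop}[High Visibility]\label{vis}
For every $Q\in\mathcal Q$ we have $D^d|K_Q|\lesssim_dM(Q)^{-1}$.
\end{prop}

\begin{proof}
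Let $K=2^{-d-2}K_Q$. Then $K\subseteq[-\frac14,\frac14]^d$, so $Q'+K\subseteq Q$. For $v\in K$, the fundamental theorem of calculus gives
\[
\E\,\frac1{|Q'|}\int_{Q'}|f_\omega(x+v)-f_\omega(x)|\dd x
\le2^d\int_0^1\E\int_{Q'}|v\cdot\nabla f_\omega(x+tv)|\dd x\dd t\le2^d\|v\|_Q\le\frac14.
\]
Let $\bar f_\omega(x)$ be the mean of $f_\omega$ over $x+K$. Averaging over $v\in K$ and using \eqref{large}, we get
\[
\E\,\frac1{|Q'|}\int_{Q'}|\bar f_\omega(x)|\dd x\ge\frac12.
\]
On the other hand, for $x\in Q'$ the measure $\nu$ has constant density $M(Q)$ on $x+K$. Lemma \ref{bisect} with $E=x+K$ therefore gives
\[
\E\,\bar f_\omega(x)^2\le\frac1{NM(Q)|K|}.
\]
By Cauchy-Schwarz, $NM(Q)|K|\le4$. Since $N\ge D^d/d!$, we are done.
\end{proof}

\section{Convex Geometry Preliminaries}

The first lemma is a form of \cite[Theorem 3.1]{Zhang}.

\begin{lem}[Wedge Product Estimate]\label{wedge}
Let $X$ be a finite measure space and let $a:X\to\R^k$ be bounded and measurable. Suppose that $\|v\|=\int_X|v\cdot a(\xi)|\dd\xi$ is a norm, with unit ball $K$. Then
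\[
|K|^{-1}\lesssim_k\int_{X^k}|a(\xi_1)\wedge\cdots\wedge a(\xi_k)|\dd\xi_1\cdots\mathrm d\xi_k.
\]
\end{lem}

\begin{proof}
For $L\in GL_k(\R)$, replacing $a$ by $L^*a$ replaces $K$ by $L^{-1}K$ and multiplies both sides by $|\det L|$. So we may assume that the maximum of $|v_1\wedge\cdots\wedge v_k|$ over $v_i\in K$ is attained at the standard basis. Then $K$ contains the $\ell^1$ unit ball, so $|K|\gtrsim_k1$. By maximality $K\subseteq[-1,1]^k$, so $\|u\|\ge k^{-1/2}$ for every Euclidean unit vector $u$.

Given vectors $a_1,\dots,a_{i-1}$ with $i\le k$, choose a unit vector $u$ orthogonal to them. Then
\[
\int_X|a_1\wedge\cdots\wedge a_{i-1}\wedge a(\xi)|\dd\xi\ge|a_1\wedge\cdots\wedge a_{i-1}|\,\|u\|\ge k^{-1/2}|a_1\wedge\cdots\wedge a_{i-1}|.
\]
Integrating in $\xi_k,\dots,\xi_1$ in turn, we see that the integral in the lemma is at least $k^{-k/2}$.
\end{proof}

\begin{lem}\label{sections}
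For every convex body $K\subseteq\R^d$ symmetric about the origin,
\[
\prod_{j=1}^n|K\cap V_j|^{p_j}\le2^{dP}BL(\mathbf V,\mathbf p)\,|K|^{P-1}.
\]
\end{lem}

\begin{proof}
Taking $f_j=\chi_{B_jK}$ in \eqref{BL} gives $|K|\le BL(\mathbf V,\mathbf p)\prod_j|B_jK|^{p_j}$. For $x\in K$ we have $x+(K\cap V_j)\subseteq2K$. So $|B_jK|\,|K\cap V_j|\le2^d|K|$ by Fubini's theorem. Combine the two inequalities.
\end{proof}

\section{The Intersection Estimate}

By a \emph{$k$-variety} $H$ we mean a Borel set of real smooth points of an algebraic variety $W\subseteq\mathbb C^d$ of pure dimension $k$ defined over $\R$. We put $\deg H=\deg W$, and we let $\sigma$ be $k$-dimensional Hausdorff measure. The real singular points are $\sigma$-null, so nothing is lost by omitting them. The real smooth points form a $k$-manifold. We write $T_yH$ for its tangent space at $y$ and $\pi_y$ for the orthogonal projection onto $T_yH$.

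We use two standard facts.
\begin{itemize}
\item \emph{The area formula} \cite[Section 3.2]{Federer}. If $\Phi:\R^d\to\R^k$ is smooth and $J\Phi$ is its Jacobian along $H$, then
\[
\int_HJ\Phi\dd\sigma=\int_{\R^k}\#\{y\in H:\Phi(y)=t,\ J\Phi(y)\ne0\}\dd t.
\]
\item \emph{B\'ezout's inequality} \cite[Example 12.3.1]{Fulton}. Polynomials of degrees at most $D_1,\dots,D_k$, where $D_i\ge1$, have at most $D_1\cdots D_k\deg W$ isolated common zeros on $W$.
\end{itemize}

We keep the notation of Section 2.

\begin{prop}[Intersection Estimate]\label{intersection}
For every $k$-variety $H$,
\[
\sum_{Q\in\mathcal Q}\int_{H\cap Q^*}\frac{\mathrm d\sigma(y)}{|K_Q\cap T_yH|}\lesssim_dD^k\deg H.
\]
\end{prop}

\begin{proof}
The case $k=0$ is trivial, so let $k\ge1$. We may assume that $H\subseteq\bigcup_{Q\in\mathcal Q}Q^*$.

Let $y\in H\cap Q^*$. Apply Lemma \ref{wedge} in $T_yH$, with $X=\mathcal F\times Q$ and $a(f,x)=\pi_y\nabla f(x)$. The unit ball in that lemma is then $K_Q\cap T_yH$. Since $Q\subseteq y+U$, we obtain
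\[
\frac1{|K_Q\cap T_yH|}\lesssim_d\int_{(\mathcal F\times U)^k}\Big|\bigwedge_{i=1}^k\pi_y\nabla f_i(y+u_i)\Big|\prod_{i=1}^k\mathrm d\mu(f_i)\dd u_i.
\]
The right side does not depend on $Q$, each $y$ lies in at most $6^d$ of the sets $Q^*$, and $\mathcal F\times U$ has total mass $(d+1)6^d$. By Tonelli's theorem, it is therefore enough to show for fixed $f_i\in\mathcal F$ and $u_i\in U$ that
\begin{equation}\label{count}
\int_H\Big|\bigwedge_{i=1}^k\pi_y\nabla f_i(y+u_i)\Big|\dd\sigma(y)\le(2D)^k\deg H.
\end{equation}

The integrand is $J\Phi(y)$ for the map $\Phi(y)=(f_i(y+u_i))_{i=1}^k$. Each $f_i$ has the form $\phi_i\circ q_i$, where $\phi_i'>0$ and $q_i$ is a polynomial of degree at most $D_i$. Here $D_i=D$ if $f_i$ is some $f_\omega$, and $D_i=1$ if $f_i$ is a coordinate function. In both cases $|f_i|\le D/D_i$ on $[-D,D]^d$. Hence $\Phi(H)$ lies in a box of volume $\prod_i(2D/D_i)$.

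Suppose that $\Phi(y)=t$ and $J\Phi(y)\ne0$. Then $y$ solves the $k$ polynomial equations $q_i(y+u_i)=\phi_i^{-1}(t_i)$. Their differentials are independent on $T_yH$, hence on its complexification $T_yW$. So $y$ is an isolated solution on $W$. By B\'ezout's inequality there are at most $\deg H\prod_iD_i$ such points for each $t$, and the area formula gives \eqref{count}.
\end{proof}

\section{Proof of Theorem \ref{planethm} and Theorem \ref{mainthm}}

It is convenient to allow multiplicities. A \emph{weighted $k$-variety} is a formal disjoint union of finitely many $k$-varieties $H_a$ with weights $\rho_a>0$. Its measure is $\rho_a\sigma$ on $H_a$, and its degree is $\sum_a\rho_a\deg H_a$. The bodies $K_Q$ do not depend on $H$, so Proposition \ref{intersection} holds for weighted varieties by linearity.

\begin{thm}[Brascamp-Lieb for Varieties]\label{varietythm}
Let $p_1,\dots,p_n>0$ have sum $P\ge1$. Let $H_j$ be a weighted $k_j$-variety with measure $\sigma_j$ and degree $A(j)$. For $\mathbf y\in\prod_jH_j$ write $BL(\mathbf y)=BL((T_{y_j}H_j)_{j=1}^n,\mathbf p)$. For each cube $Q$ let
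\[
G(Q)=\inf\prod_{j=1}^n\Big(\int_{H_j\cap Q^*}s_j\dd\sigma_j\Big)^{p_j},
\]
where the infimum is over all integrable $s_j:H_j\cap Q^*\to[0,\infty)$ such that
\begin{equation}\label{admissible}
\prod_{j=1}^ns_j(y_j)^{p_j}\ge BL(\mathbf y)^{-1}\qquad\text{for all }\mathbf y\in\prod_j(H_j\cap Q^*).
\end{equation}
Then
\[
\sum_QG(Q)\lesssim_{d,P}\prod_{j=1}^nA(j)^{p_j}.
\]
\end{thm}

\begin{proof}
It suffices to bound $\Sigma=\sum_{Q\in\mathcal Q}g(Q)$, where $\mathcal Q$ is a finite set of cubes and the $g(Q)$ are real numbers with $0<g(Q)\le G(Q)$. Carry out the construction of Section 2 with $M(Q)=g(Q)/\Sigma$. For $Q\in\mathcal Q$, put $K=DK_Q$ and
\[
s_j(y)=\frac1{|K\cap T_yH_j|},\qquad S_j(Q)=\int_{H_j\cap Q^*}s_j\dd\sigma_j.
\]
Proposition \ref{intersection} says that $\sum_{Q\in\mathcal Q}S_j(Q)\lesssim_dA(j)$. Lemma \ref{sections} and Proposition \ref{vis} give
\[
\prod_js_j(y_j)^{p_j}\ge2^{-dP}BL(\mathbf y)^{-1}|K|^{1-P}\gtrsim_{d,P}BL(\mathbf y)^{-1}M(Q)^{P-1}.
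\]
This is \eqref{admissible} up to a factor independent of $\mathbf y$. By homogeneity,
\[
\Sigma\,M(Q)^P\le G(Q)M(Q)^{P-1}\lesssim_{d,P}\prod_jS_j(Q)^{p_j}.
\]
Take $P$-th roots, sum over $Q$, and apply H\"older's inequality. Since $\sum_QM(Q)=1$, we get
\[
\Sigma^{1/P}\lesssim_{d,P}\prod_j\Big(\sum_{Q\in\mathcal Q}S_j(Q)\Big)^{p_j/P}\lesssim_d\prod_jA(j)^{p_j/P}.\qedhere
\]
\end{proof}

To pass to slabs, note that a $k$-slab $T$ with core $L$ satisfies
\begin{equation}\label{slab}
\chi_T(x)\lesssim_d\sigma(L\cap Q^*)\qquad\text{for }x\in Q.
\end{equation}
Indeed, if $x\in T$, then $Q^*$ contains the unit disc of $L$ centered at the point of $L$ nearest to $x$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
For fixed $\mathbf p$, the Brascamp-Lieb constant is a continuous function of the linear maps \cite[Theorem 1.1]{BBCF}. So we can choose $\delta$ such that $BL(\mathbf V',\mathbf p)\le\Lambda:=2BL(\mathbf V,\mathbf p)$ whenever each $V_j'$ is within $\delta$ of $V_j$. (Local boundedness \cite{BBFL} would suffice, with a less explicit $\Lambda$.)

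Let $H_j$ be the disjoint union of the cores of the slabs in $\mathbb T_j$, each with weight $1$. Then $A(j)=|\mathbb T_j|$. If all the sets $H_j\cap Q^*$ are nonempty, \eqref{admissible} forces $\prod_j(\inf s_j)^{p_j}\ge\Lambda^{-1}$. Hence, for every cube $Q$ and every $x\in Q$,
\[
\Lambda\,G(Q)\ge\prod_j\sigma_j(H_j\cap Q^*)^{p_j}\gtrsim_{d,P}\prod_j\Big(\sum_{T\in\mathbb T_j}\chi_T(x)\Big)^{p_j},
\]
where the last step is \eqref{slab}. Integrate over $Q$, sum over $Q$, and apply Theorem \ref{varietythm}.
\end{proof}

\begin{cor}\label{equal}
In Theorem \ref{varietythm}, suppose that every $p_j$ equals $1/\tau$. Then
\begin{equation}\label{equaleq}
\sum_Q\Big(\int_{\prod_j(H_j\cap Q^*)}BL(\mathbf y)^{-\tau}\dd\sigma_1\cdots\mathrm d\sigma_n\Big)^{1/\tau}\lesssim_{d,P}\prod_{j=1}^nA(j)^{1/\tau}.
\end{equation}
If moreover $\sum_jk_j=d$ and $\tau=n-1$, then \eqref{equaleq} holds with $|T_{y_1}H_1\wedge\cdots\wedge T_{y_n}H_n|$ in place of $BL(\mathbf y)^{-\tau}$.
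\end{cor}

\begin{proof}
Raise \eqref{admissible} to the power $\tau$ and integrate. This shows that the term of $Q$ in \eqref{equaleq} is at most $G(Q)$, which proves the first claim.

For the second, we check that $BL(\mathbf V,\mathbf p)^{-\tau}\ge w:=|V_1\wedge\cdots\wedge V_n|$. We may assume $w>0$. The addition map $L:V_1\times\cdots\times V_n\to\R^d$ has Jacobian $w$. The map $B_jL$ does not depend on the $j$-th variable, and as a map $\prod_{i\ne j}V_i\to V_j^\perp$ it also has Jacobian $w$. The Loomis-Whitney inequality on a product of $n$ measure spaces \cite{Finner} states that $\int\prod_jg_j^{1/(n-1)}\le\prod_j\|g_j\|_1^{1/(n-1)}$ when each $g_j\ge0$ is a function of the variables other than the $j$-th. With $g_j=f_j\circ B_jL$ it gives
\[
\int_{\R^d}\prod_j(f_j\circ B_j)^{1/\tau}\le w\prod_j\Big(w^{-1}\int f_j\Big)^{1/\tau}=w^{-1/\tau}\prod_j\Big(\int f_j\Big)^{1/\tau}.\qedhere
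\]
\end{proof}

A unit ball centered in $Q$ lies in $Q^*$. So the first claim, with each $H_j$ listed $\tau_j$ times, gives \cite[Theorem 8.1]{Zhang} for the exponents $\tau_j/\tau$. The second claim gives \cite[Theorem 6.1]{Zhang}.

\begin{proof}[Proof of Theorem \ref{planethm}]
Discard the slabs of weight zero, and let $H_j$ be the disjoint union of the cores of the $T_{j,a}$ with weights $\rho_{j,a}$. Then $A(j)=\sum_a\rho_{j,a}$. Apply the second claim of Corollary \ref{equal} together with \eqref{slab}. The constant depends only on $d$ because $2\le n\le d$.
\end{proof}

\begin{rem}
The same proof gives the local refinement \cite[Theorem 1.7]{ZK}. There the cubes lie within distance $R>1$ of the origin, and $BL$ is the best constant in \eqref{BL} when the left side is integrated over $B(0,R)$ and the $f_j$ are constant on the cubes of a unit grid. Take $D\sim_dR$ and $K=RK_Q\subseteq B(0,R)$. On a line, $f_\omega$ is constant or takes each value at most $D$ times, so its total variation is at most $2D$. Hence $\|v\|_Q\lesssim_dD|v|$, and $K$ contains a ball $B(0,c_d)$. The grid cubes of $V_j^\perp$ that meet $B_jK$ therefore lie in $C_dB_jK$. Taking $f_j$ to be the indicator of their union proves Lemma \ref{sections} for this $K$ and the local constant, with a larger dimensional constant in place of $2^d$. The rest of the proof of Theorem \ref{varietythm} is unchanged.
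\end{rem}

\begin{thebibliography}{BBCF17}

\bibitem[BBCF17]{BBCF}
J.~Bennett, N.~Bez, M.~G. Cowling, and T.~C. Flock, \emph{Behaviour of the Brascamp-Lieb constant}, Bull. Lond. Math. Soc. \textbf{49} (2017), 512--518.

\bibitem[BBFL18]{BBFL}
J.~Bennett, N.~Bez, T.~C. Flock, and S.~Lee, \emph{Stability of the Brascamp-Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018), 543--569.

\bibitem[BCT06]{BCT}
J.~Bennett, A.~Carbery, and T.~Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem[BG11]{BG}
J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem[CV13]{CV}
A.~Carbery and S.~I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk-Ulam theorem}, J. Funct. Anal. \textbf{264} (2013), 1643--1663.

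\bibitem[Col63]{Coleman}
A.~J. Coleman, \emph{Structure of fermion density matrices}, Rev. Mod. Phys. \textbf{35} (1963), 668--686.

\bibitem[Dvi09]{Dvir}
Z.~Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

\bibitem[Fed69]{Federer}
H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fin92]{Finner}
H.~Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gut10]{Guth}
L.~Guth, \emph{The endpoint case of the Bennett-Carbery-Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem[LS10]{LS}
E.~H. Lieb and R.~Seiringer, \emph{The stability of matter in quantum mechanics}, Cambridge University Press, 2010.

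\bibitem[Zha18]{Zhang}
R.~Zhang, \emph{The endpoint perturbed Brascamp-Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018), 555--581; arXiv:1510.09132.

\bibitem[ZK20]{ZK}
P.~Zorin-Kranich, \emph{Kakeya-Brascamp-Lieb inequalities}, Collect. Math. \textbf{71} (2020), 471--492; arXiv:1807.09604.

\end{thebibliography}

\end{document}
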